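\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\BA}{\mathbb A}\newcommand{\BC}{\mathbb C}\newcommand{\BP}{\mathbb P}
\newcommand{\BQ}{\mathbb Q}\newcommand{\BZ}{\mathbb Z}\newcommand{\Qbar}{\overline{\BQ}}
\newcommand{\CB}{\mathcal B}\newcommand{\CC}{\mathcal C}\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}\newcommand{\CI}{\mathcal I}\newcommand{\CK}{\mathcal K}
\newcommand{\CQ}{\mathcal Q}\newcommand{\CT}{\mathcal T}\newcommand{\CU}{\mathcal U}
\newcommand{\CW}{\mathcal W}\newcommand{\OO}{\mathscr O}\newcommand{\HH}{\mathrm H}
\newcommand{\Fm}{\mathfrak m}\newcommand{\onto}{\twoheadrightarrow}
\newcommand{\lExt}{\mathscr E\!xt}\newcommand{\lHom}{\mathscr H\!om}
\DeclareMathOperator{\Hilb}{Hilb}\DeclareMathOperator{\Quot}{Quot}
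\DeclareMathOperator{\Alg}{Alg}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\soc}{soc}\DeclareMathOperator{\GL}{GL}

\newtheorem{thm}{Theorem}\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{conventions*}{Conventions}

\title[Torsion and universality for Hilbert and Quot schemes of points]{Torsion and integral universality \\ for Hilbert and Quot schemes of points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hilbert schemes, Quot schemes, integral cohomology, motives}
\subjclass[2020]{Primary 14C05; Secondary 14C15, 14F25.}

\begin{document}
\begin{abstract}
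We prove that, for every fixed $n\geq 12$, the integral cohomology of the Hilbert schemes $\Hilb^d(\BA^n)$ contains torsion of every order. For every fixed $n\geq 40$, we prove that the integral cohomology of any smooth projective variety over $\Qbar$ is, up to a Tate twist, a direct summand of the cohomology of some $\Hilb^d(\BA^n)$, and that its integral motive is a direct summand of the motive of the punctual Hilbert scheme. The same holds for Quot schemes of any rank, and for Hilbert schemes of smooth projective $n$-folds.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The Hilbert scheme of points in the plane has a cell decomposition, by Ellingsrud--Str{\o}mme \cite{ES}, so its cohomology is a free abelian group spanned by algebraic classes. Parts of this statement hold much more widely. Totaro \cite{To1} proved that if a smooth projective surface has torsion-free cohomology, then so do its Hilbert schemes of points. Quot schemes of points on projective surfaces are singular, but their cohomology is still pure \cite{JKMRS}. At the opposite extreme, the Hilbert scheme of $\BA^\infty$ is $\BA^1$-homotopy equivalent to an infinite Grassmannian \cite{HJNTY}, and Aumonier, Graffeo, Monavari, Moschetti and Ricolfi \cite{AGMMR} proved that
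\begin{equation}\label{eqn:stable}
\HH^\ast(\Quot^d(\OO_{\BA^\infty}^{\oplus r}),\BZ)\cong \BZ[c_1,\ldots,c_d]/(c_d^r).
\end{equation}
They also show that the cohomology of $\Quot^d(\OO_{\BA^n}^{\oplus r})$ is torsion-free and of Tate type in degrees at most $2(n+r-d)$.

This paper is about the cohomology which \eqref{eqn:stable} approximates: we fix $n$ and ask what can occur outside the stable range. The corresponding question for classes in the Grothendieck ring is raised in \cite{GMMR}. Our main result is that the integral cohomology of every smooth projective variety over $\Qbar$ occurs, in a single dimension.

\begin{thm}[Section \ref{sec:main}]\label{thmA}
Let $V$ be a smooth connected projective variety defined over $\Qbar$. There are infinitely many $d$ with the following property. Let $n\geq 40$, and let $H$ be either
\begin{itemize}
\item the punctual Quot scheme $\Quot^d(\OO_{\BA^n}^{\oplus r})_0$, for any $r\geq 1$, or
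\item the Hilbert scheme $\Hilb^{d'}(X)$, for any smooth projective $n$-fold $X$ and any $d'\geq d$.
\end{itemize}
Then there is an integer $c$ such that
\begin{enumerate}
\item $\HH^i(V,\BZ)(-c)$ is a direct summand of the mixed Hodge structure $\HH^{i+2c}(H,\BZ)$, for all $i$;
\item $M(V)(c)[2c]$ is a direct summand of Voevodsky's motive $M(H)$, with integral coefficients.
\end{enumerate}
Statement $(1)$ also holds for $H=\Quot^d(\OO_{\BA^n}^{\oplus r})$.
\end{thm}

For instance, Godeaux--Serre varieties show that every finite abelian group is a direct summand of $\HH^\ast(\Hilb^d(\BA^{40}),\BZ)$ for some $d$. If one only asks for torsion, a lower dimension suffices.

\begin{thm}[Section \ref{sec:torsion}]\label{thmB}
Fix an integer $\ell\geq 2$. There are infinitely many $d$ such that, for all $n\geq 12$ and $r\geq 1$, the group
\[
\HH^\ast(\Quot^d(\OO_{\BA^n}^{\oplus r}),\BZ)
\]
has an element of order $\ell$. The same is true of $\HH^\ast(\Hilb^{d'}(X),\BZ)$, for every smooth projective variety $X$ of dimension at least $12$ and every $d'\geq d$.
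\end{thm}

We know of no earlier example of torsion in the cohomology of $\Hilb^d(\BA^n)$. Note that $d$ does not depend on $n$ or $r$. Thus the torsion is present at every level $n\geq 12$, although the limit \eqref{eqn:stable} has none. Our method says nothing about torsion for $3\leq n\leq 11$, and we do not estimate $d$.

\smallbreak
The closest earlier results concern singularities and birational types. Following Vakil \cite{Va} and Erman \cite{Er}, Jelisiejew \cite{Je2} proved Murphy's law up to retraction for Hilbert schemes of points of $\BA^{16}$. Using his method, Farkas--Pandharipande--Sammartano \cite{FPS} found components of Hilbert schemes of points of $\BA^{12}$ which dominate moduli spaces of curves. The retractions in these works are local, and their fibres are not controlled. This is not enough to detect torsion classes, which vanish on small Zariski open sets. We need a global retraction, defined on a smooth open set. Let $\Alg_d$ denote the stack of commutative algebras of rank $d$.

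\begin{thm}[Theorem \ref{thm:realise}]\label{thmC}
Every smooth connected projective variety defined over $\Qbar$ is, for infinitely many $d$, a retract of a smooth open substack of $\Alg_d$ parametrising local algebras of embedding dimension $40$.
\end{thm}

The argument is organised as follows. In Section \ref{sec:retract} we show that such a retraction splits off the motive. In Section \ref{sec:segre} we attach to a sheaf on $\BP^{m-1}$ an explicit fat point on the cone over the Segre variety $\BP^1\times\BP^{m-1}$, and we determine all its deformations in $\BA^{2m}$. This is the main step. We use the small tangent space method of Iarrobino--Emsalem \cite{IE}. The choice of the cone was suggested by the doubling of variables in \cite{Je2} and by the ideals on the quadric cone in \cite{SS}, see also \cite{Je1}. In Section \ref{sec:rigid} we obtain suitable sheaves from subschemes of rigid varieties. In Section \ref{sec:main} we find any $V$ in the Hilbert scheme of a rigid ninefold, and in Section \ref{sec:torsion} we use Beauville surfaces instead.

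\begin{conventions*}
The base field is $\BC$, and points are closed points. We write $\Hilb^d(\BA^n)_0$ and $\Quot^d(\OO_{\BA^n}^{\oplus r})_0$ for the projective schemes of quotients supported at the origin. Cohomology and motives only depend on the reduced structure.
\end{conventions*}

\section{Quot schemes and retractions}\label{sec:retract}

\subsection{The stack of algebras}
The stack $\Alg_d$ is algebraic and of finite type, see \cite{Po}. If $X$ is a smooth quasiprojective variety, the forgetful morphism $\Hilb^d(X)\to\Alg_d$ is smooth. Indeed, maps from affine schemes to $X$ extend over nilpotent thickenings, and being a closed immersion is an open condition.

\begin{definition}\label{def:realised}
A smooth connected projective variety $V$ is \emph{realised in dimension $n_0$} if, for infinitely many $d$, there are
\begin{itemize}
\item a smooth open substack $\CU\subset\Alg_d$ whose points are non-reduced local algebras,
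\item a morphism $\sigma\colon V\to\Hilb^d(\BA^{n_0})_0$ whose image in $\Alg_d$ lies in $\CU$, and
\item a morphism $p\colon\CU\to V$ such that $p\circ\sigma=\mathrm{id}_V$.
\end{itemize}
\end{definition}

\subsection{Splitting the motive}

\begin{lemma}\label{lemma:split}
Let $H$ be a reduced projective scheme, $U\subset H$ a smooth open subscheme and $V$ a smooth connected projective variety. If there are morphisms $\sigma\colon V\to U$ and $p\colon U\to V$ with $p\circ\sigma=\mathrm{id}_V$, then statements $(1)$ and $(2)$ of Theorem \ref{thmA} hold for $H$.
\end{lemma}

\begin{proof}
We may assume that $U$ is connected. Set $c=\dim U-\dim V$. Choose a smooth projective compactification $\overline U$ on which the inclusion and $p$ extend to morphisms $\pi\colon\overline U\to H$ and $\overline p\colon\overline U\to V$. Then $\pi^{-1}(U)=U$. Consider the morphisms of integral mixed Hodge structures
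\[
\HH^i(V)(-c)\xrightarrow{\sigma_\ast}\HH_c^{i+2c}(U)\longrightarrow\HH^{i+2c}(H)\xrightarrow{\pi^\ast}\HH^{i+2c}(\overline U)\xrightarrow{\overline p_\ast}\HH^i(V)(-c).
\]
The first three compose to the Gysin map of $\sigma\colon V\to\overline U$, so the total composite is the identity. This proves (1).

For (2), apply duality \cite[\S 4.3]{Vo} to $M(V)\to M(U)\to M(\overline U)\to M(V)$. We obtain morphisms
\[
M(V)(c)[2c]\longrightarrow M(\overline U)\longrightarrow M^c(U)\longrightarrow M(V)(c)[2c]
\]
whose composite is the identity. The middle arrow is restriction to an open subset, and it factors through $\pi_\ast\colon M(\overline U)\to M(H)$ because $\pi^{-1}(U)=U$.
\end{proof}

\begin{prop}\label{prop:consequence}
If $V$ is realised in dimension $n_0$, the conclusions of Theorem \ref{thmA} hold for all $n\geq n_0$.
\end{prop}

\begin{proof}
Take $d$ and $\CU$ as in Definition \ref{def:realised}. The preimage of $\CU$ in $\Hilb^d(\BA^n)$ is smooth, open and translation invariant. The barycentre identifies it with $U_0\times\BA^n$, where $U_0$ is smooth. Since all its points are local, $U_0$ is an open subscheme of the reduced punctual Hilbert scheme. It contains the image of $\sigma$, via $\BA^{n_0}\subset\BA^n$. The quotients of $\OO^{\oplus r}_{\BA^n}$ generated by the first section form an open subscheme of the Quot scheme, which is a vector bundle over $\Hilb^d(\BA^n)$. Lemma \ref{lemma:split} applies to the restriction of this bundle to $U_0$, and this settles the punctual Quot scheme. Its inclusion in $\Quot^d(\OO^{\oplus r}_{\BA^n})$ is a homotopy equivalence by \cite[Lemma 4.2]{AGMMR}, which extends \cite[Cor.~2.3]{To2}. This gives (1) for the full Quot scheme.

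Finally, the products of an algebra in $\CU$ with an \'etale algebra of rank $d'-d$ form an open substack $\CU\times B\mathfrak S_{d'-d}$ of $\Alg_{d'}$. Its preimage in $\Hilb^{d'}(X)$ is smooth and maps to $V$. We obtain a section by placing the family $\sigma$ at a point of $X$ through local coordinates, and adding $d'-d$ other fixed points. Apply Lemma \ref{lemma:split} again.
\end{proof}

\section{Fat points on the Segre cone}\label{sec:segre}

\subsection{Admissible families}
Fix $m\geq 3$, and write $\BP=\BP^{m-1}$ and $\OO=\OO_\BP$. Let $V$ be a smooth connected projective variety.

\begin{definition}\label{def:admissible}
An \emph{admissible family} for $V$ on $\BP$ consists of a smooth irreducible variety $\CB$, a morphism $q\colon\CB\to V$ with a section, and a flat family $(\CF_b)_{b\in\CB}$ of coherent sheaves on $\BP$, such that
\begin{enumerate}
\item[(a)] the support of $\CF_b$ has codimension at least $2$, and $\HH^i(\CF_b(j))=0$ for $i>0$ and $j\geq 0$;
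\item[(b)] the Kodaira--Spencer map $T_b\CB\to\Ext^1(\CF_b,\CF_b)$ is surjective for all $b$;
\item[(c)] $\dim\Ext^1(\CF_b,\CF_b(1))-\dim\Hom(\CF_b,\CF_b(1))$ does not depend on $b$;
\item[(d)] if $\CF_b\cong g^\ast\CF_{b'}$ for some $g\in\Aut\BP$, then $q(b)=q(b')$;
\item[(e)] the restriction of the family along the section is globally generated on $V\times\BP$.
\end{enumerate}
\end{definition}

This section is devoted to the following result.

\begin{theorem}\label{thm:transfer}
If $V$ has an admissible family on $\BP^{m-1}$, then $V$ is realised in dimension $2m$, by algebras of embedding dimension $2m$.
\end{theorem}

By (e) there is a family of surjections $\OO^{\oplus\rho}\onto\CF_v$, for $v\in V$, with kernels $\CK_v$. Let $z_1,\ldots,z_m$ be the coordinates on $\BP$. Fix an even integer $k\geq\max(4,4\rho)$ such that, for all $v$, the sheaf $\CK_v$ is $k$-regular and the Koszul complex
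\begin{equation}\label{eqn:koszul}
\HH^0(\CF_v(s-1))^{\oplus m}\longrightarrow\HH^0(\CF_v(s))^{\oplus\binom m2}\longrightarrow\HH^0(\CF_v(s+1))^{\oplus\binom m3}
\end{equation}
of $z_1,\ldots,z_m$ is exact for $s\geq k$. Every large even $k$ works, by Serre vanishing, since the Koszul complex is an exact complex of vector bundles on $\BP$. As $m\geq 3$, the analogue of \eqref{eqn:koszul} for $\OO$ is exact for all $s$.

\subsection{The ideals}
Set $P=\BC[u_0,u_1]$ and $S=\BC[z_1,\ldots,z_m]$. The coordinate ring of the Segre cone is
\[
B=\bigoplus_{s\geq 0}P_s\otimes S_s=R/K,\qquad R=\BC[x_1,\ldots,x_m,y_1,\ldots,y_m],
\]
where $x_i=u_0z_i$ and $y_i=u_1z_i$ in $B$, and $K$ is generated by the minors $q_{ij}=x_iy_j-x_jy_i$. We denote by $\Fm\subset R$ the ideal of the origin, and we view $B_s$ as $\HH^0(P_s\otimes\OO(s))$.

Fix $v\in V$ and write $\CF=\CF_v$ and $\CK=\CK_v$. Set $\mu_i=u_0^{k-i}u_1^i$ and $\Theta=\{2,6,\ldots,4\rho-2\}$. We regard $\CK$ as a subsheaf of $\bigoplus_{i\in\Theta}\mu_i\OO$, and define
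\[
\CW=\CK\oplus\bigoplus_{\substack{0\leq i\leq k\text{ even}\\ i\notin\Theta}}\mu_i\OO\ \subset\ P_k\otimes\OO.
\]
Let $\CI_s\subset P_s\otimes\OO$ be $P_{s-k}\cdot\CW$ if $s\geq k$, and $0$ if $s<k$. Then $\bar I=\bigoplus_s\HH^0(\CI_s(s))$ is an ideal of $B$. We denote its preimage by $I=I_v\subset R$, and we set $A=R/I$.

A map $\lambda\colon P_{k+2}\otimes\OO\to\CF$ induces, through multiplication in $P$, maps
\[
\lambda_j\colon P_{k+2-j}\otimes\OO\longrightarrow P_j^\vee\otimes\CF,\qquad j=0,1,2.
\]
We also set $\CG_s=(P_s\otimes\OO)/(\CI_{s+1}:P_1)$.

\begin{lemma}\label{lemma:ideals}
The following hold.
\begin{enumerate}
\item The map $P_{s-k}\otimes\CW\to\CI_s$ is a split surjection for $s\geq k$, and an isomorphism for $s=k+1$. For $s\geq k+3$ we have $\CI_s=P_s\otimes\OO$.
\item There is a map $\lambda\colon P_{k+2}\otimes\OO\to\CF$ with $\ker\lambda=\CI_{k+2}$ and $\ker\lambda_1=\CI_{k+1}$. Each $\lambda_j$ is surjective, and its kernel is a direct sum of copies of $\OO$ and $\CK$.
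\item We have $\CG_s=P_s\otimes\OO$ for $s<k$, $\CG_k=P_2^\vee\otimes\CF$, $\CG_{k+1}=P_1^\vee\otimes\CF$, and $\CG_s=0$ for $s\geq k+2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We index monomials by the exponent of $u_1$. The sheaves $u_0\CW$ and $u_1\CW$ involve only even and only odd monomials respectively, so $\CI_{k+1}=u_0\CW\oplus u_1\CW$. The set $\Theta$ contains neither $0$ nor $k$, and no two consecutive even numbers. Hence every even monomial of degree $k+2$, and every monomial of higher degree, is a multiple of some $\mu_i$ with $i\notin\Theta$ even. The odd part of $\CI_{k+2}$ is $u_0u_1\CW$. This proves (1).

Let $\lambda$ be the surjection $\OO^{\oplus\rho}\onto\CF$ on the monomials indexed by $\Theta+1$, and zero on the others. The two components of $\lambda_1$ are copies of this surjection on the index sets $\Theta+1$ and $\Theta$. The three components of $\lambda_2$ are copies of it on $\Theta+1$, $\Theta$ and $\Theta-1$. These sets are disjoint, which gives (2).

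For (3), we have $(\CI_{k+2}:P_1)=\ker\lambda_1$ and $(\CI_{k+1}:P_1)=\ker\lambda_2$. Moreover $(\CW:P_1)=0$, because multiplication by one of $u_0,u_1$ makes any given monomial odd.
\end{proof}

By (1) and the regularity of $\CK$, the ideal $I$ contains $\Fm^{k+3}$ and is generated by the $q_{ij}$ and by lifts of $W=\HH^0(\CW(k))$. The ideals $I_v$ form a flat family, so they define a morphism $\sigma\colon V\to\Hilb^d(\BA^{2m})_0$. The length $d$ tends to infinity with $k$.

By the definition of $\CG_s$, the kernel of the natural map $\pi_s\colon A_s\to\HH^0(\CG_s(s))$ is the degree $s$ part of the socle of $A$. This part vanishes for $s<k$ and for $s=k+1$. For the same reason, if $a_1,\ldots,a_m\in A_s$, then
\begin{equation}\label{eqn:linear}
\sum_ix_ia_i=\sum_iy_ia_i=0\quad\Longrightarrow\quad\sum_iz_i\,\pi_s(a_i)=0.
\end{equation}
Finally, $\lambda$ identifies $A_{k+2}$ with $\HH^0(\CF(k+2))$.

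\subsection{A smooth family of deformations}
We construct a tower of smooth irreducible varieties $\CT\to\CQ'\to\CQ\to\CB$, with smooth transition maps.

By (a), the pairs $(b,\lambda\colon P_{k+2}\otimes\OO\to\CF_b)$ form a vector bundle over $\CB$. Let $\CQ$ be the open subset where $\lambda_0,\lambda_1,\lambda_2$ are surjective with $k$-regular kernels. The exact sequence
\[
\Hom(P_{k+2}\otimes\OO,\CF_b)\longrightarrow\Hom(\ker\lambda,\CF_b)\longrightarrow\Ext^1(\CF_b,\CF_b)
\]
and (b) show that the differential of the map to the Quot scheme is a surjection
\begin{equation}\label{eqn:versal}
T_{(b,\lambda)}\CQ\onto\Hom(\ker\lambda,\CF_b).
\end{equation}

Applying $\Hom(-,\CF_b(1))$ to the surjection $\lambda_1$, we see from (a) and (c) that the spaces $\Hom(\ker\lambda_1,\CF_b(1))$ have constant dimension. As $\CQ$ is reduced, they are the fibres of a vector bundle $\CQ'\to\CQ$. We write its points as $(b,\lambda,\eta)$.

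For $f\in R$, let $f_s$ be the component of degree $s$ of its image in $B$. To a point of $\CQ'$ we attach the subspaces
\begin{align*}
J^+&=\{f\in\Fm^2\mid f_s=0\text{ for }s<k,\ \lambda_2(f_k)=0,\ \lambda(gf_{k+1})=\eta(gf_k)\text{ for }g\in P_1\},\\
J^-&=\{f\in\Fm^3\mid f_s=0\text{ for }s\leq k,\ \lambda_1(f_{k+1})=0,\ \lambda(f_{k+2})=\eta(f_{k+1})\}.
\end{align*}
The maps $\lambda_j$ are surjective on sections in all twists $\geq k$, so $J^+$ and $J^-$ have constant codimension in $R$. Both contain $\Fm^{k+3}$. Multiplying by $gz_i$, one sees that $R_1J^+\subset J^-\subset J^+$. Hence \emph{every} subspace $J$ with $J^-\subset J\subset J^+$ is an ideal.

Consider the Grassmann bundle over $\CQ'$ of such subspaces $J$ of codimension $d$ in $R$. Let $\CT$ be the subset where
\begin{equation}\label{eqn:open}
J\to(K+\Fm^3)/\Fm^3\text{ is surjective}\qquad\text{and}\qquad J\cap(J^-+\Fm^{k+2})=J^-.
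\end{equation}
It is open, as $J^-+\Fm^{k+2}$ also has constant codimension. For $\lambda$ as in Lemma \ref{lemma:ideals} and $\eta=0$, we have $J^-=\Fm I$ and $J^+/I=\soc A$. Thus $I=I_v$ defines a point $\tau_v\in\CT$.

Let $G$ be the automorphism group of the algebra $R/\Fm^{k+3}$. Changing coordinates and translating, we obtain a morphism
\[
\Phi\colon\BA^{2m}\times G\times\CT\longrightarrow\Hilb^d(\BA^{2m}).
\]

\subsection{The tangent space}

\begin{prop}\label{prop:tangent}
For every $v\in V$, the differential of $\Phi$ at $(0,1,\tau_v)$ is surjective.
\end{prop}

\begin{proof}
Let $\mathsf T\subset\Hom_R(I,A)$ be its image. The factor $\BA^{2m}\times G$ shows that $\mathsf T$ contains the restrictions of all derivations $R\to A$. The fibre of the Grassmann bundle shows that $\mathsf T$ contains $\Hom(I/\Fm I,\soc A)$, that is, all homomorphisms vanishing on $\Fm I$. Let $\varphi\in\Hom_R(I,A)$ be homogeneous of degree $e$. We show that $\varphi\in\mathsf T$.

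\smallbreak
\emph{Step 1: we may assume $\varphi(K)=0$.} Set $s=e+2$. There is nothing to do if $s<0$. We have the syzygies
\[
x_iq_{jl}-x_jq_{il}+x_lq_{ij}=0,\qquad y_iq_{jl}-y_jq_{il}+y_lq_{ij}=0.
\]
By \eqref{eqn:linear}, the sections $\pi_s\varphi(q_{ij})$ of $\CG_s(s)$ form a Koszul cocycle. By \eqref{eqn:koszul} and Lemma \ref{lemma:ideals}(3), it is a coboundary:
\[
\pi_s\varphi(q_{ij})=z_i\gamma_j-z_j\gamma_i,\qquad\gamma_i\in\HH^0(\CG_s(s-1)).
\]
Each $\gamma_i$ lifts to $P_s\otimes S_{s-1}$. This needs an argument only for $s=k$ and $s=k+1$, where it follows from the $k$-regularity of $\ker\lambda_2$ and $\ker\lambda_1$. Write the lift as $u_0\beta_i-u_1\alpha_i$, with $\alpha_i,\beta_i\in B_{s-1}$. The derivation $D$ with $D(x_i)=\alpha_i$ and $D(y_i)=\beta_i$ has degree $e$, and
\[
D(q_{ij})=z_i(u_0\beta_j-u_1\alpha_j)-z_j(u_0\beta_i-u_1\alpha_i).
\]
So $\varphi-D$ sends the $q_{ij}$ to the socle. The $q_{ij}$ are independent in $I/\Fm I$, so after subtracting an element of degree $e$ of $\Hom(I/\Fm I,\soc A)$ we have $\varphi(K)=0$.

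\smallbreak
\emph{Step 2: $\varphi$ comes from a map of sheaves.} Now $\varphi$ is a $B$-linear map $\bar I\to A$, and it is determined by its restriction to $W$. Set $s=k+e$. If $\sum z_iw_i=0$ with $w_i\in W$, then $\sum x_iw_i=\sum y_iw_i=0$ in $B$, so $\sum z_i\,\pi_s\varphi(w_i)=0$ by \eqref{eqn:linear}. The sheaf $\CW(k)$ is $0$-regular, hence it is the quotient of $W\otimes\OO$ by its linear syzygies \cite[Prop.~1.8.8]{La}. Therefore $\pi_s\varphi|_W$ is induced by a map of sheaves
\[
\psi\colon\CW\longrightarrow\CG_{k+e}(e).
\]

\smallbreak
\emph{Step 3: conclusion.} Suppose $e<0$. Then $\CG_{k+e}$ is a trivial bundle. By (a), $\CW$ agrees with a trivial bundle outside a subset of codimension $2$, so $\psi=0$. As $\pi_{k+e}$ is injective, $\varphi=0$.

Suppose $e\geq 2$. Then $\varphi$ takes values in $A_{k+2}\subset\soc A$, so $\varphi\in\mathsf T$.

Suppose $e=1$. Then $\psi$ is adjoint to a map $\eta\colon\CI_{k+1}=P_1\otimes\CW\to\CF(1)$. The map $\varphi$ is induced by $\eta$ on $\bar I_{k+1}$, and it vanishes in higher degrees. View $\eta$ as a vertical tangent vector of $\CQ'\to\CQ$, lift it to $\CT$, and let $\varphi'\in\mathsf T$ be its image. The restriction of $\varphi'$ to $\Fm I$ is determined by the first order deformation of $J^-$. By the definition of $J^-$ it equals the restriction of $\varphi$. So $\varphi-\varphi'$ vanishes on $\Fm I$, and $\varphi\in\mathsf T$.

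Suppose $e=0$. Then $\psi$ is adjoint to a map $P_2\otimes\CW\to\CF$. Composing with a splitting of $P_2\otimes\CW\onto\CI_{k+2}$, we get a map $\chi\colon\ker\lambda\to\CF$ which induces $\varphi$ on $\bar I_{k+2}$. By \eqref{eqn:versal}, $\chi$ comes from a tangent vector to $\CQ$. Lift it to $\CQ'$ along the zero section, and then to $\CT$, and let $\varphi'\in\mathsf T$ be its image. Along this vector $J^-$ stays homogeneous and contains $\Fm K$. So the restriction of $\varphi-\varphi'$ to $\Fm I$ has degree $0$, factors through $\bar I_{\geq k+1}$, and vanishes on $\bar I_{\geq k+2}$. It then sends $\bar I_{k+1}$ to the degree $k+1$ part of the socle, which is zero. Again $\varphi-\varphi'$ vanishes on $\Fm I$, and $\varphi\in\mathsf T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transfer}]
A morphism from a smooth variety to a scheme of finite type is smooth at every point where its differential is surjective. To see this, embed the target locally in a smooth variety with the same tangent space. The composite is smooth, and this forces the embedding to be a local isomorphism. Thus the open set $\Omega$ where $\Phi$ is smooth contains all the points $(0,1,\tau_v)$. The image of the smooth morphism $\Omega\to\Alg_d$ is a smooth open substack $\CU$. It contains the image of $\sigma$, and its points are local algebras of embedding dimension $2m$.

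Let $\widetilde p\colon\Omega\to\CB\to V$ be the projection. We claim that its value at a point only depends on the isomorphism class of the algebra. Let $J,J'\in\CT$ lie over $(b,\lambda)$ and $(b',\lambda')$, and suppose $R/J\cong R/J'$. Passing to associated graded algebras, we find a linear automorphism of $R$ sending the ideal of initial forms of $J$ to that of $J'$. By \eqref{eqn:open}, the ideal of initial forms of $J$ agrees with $K$ in degree $2$, and with the preimage of $\HH^0((\ker\lambda)(k+2))$ in degree $k+2$. The same holds for $J'$. So the automorphism preserves the Segre variety. Since $m\neq 2$, it comes from $\GL_2\times\GL_m$. The sheaves $(\ker\lambda)(k+2)$ and $(\ker\lambda')(k+2)$ are globally generated, so it carries one to the other. Hence $\CF_b\cong g^\ast\CF_{b'}$ for some $g\in\Aut\BP$, and the claim follows from (d).

The scheme $\Omega\times_\CU\Omega$ is smooth, hence reduced, so the two pullbacks of $\widetilde p$ to it coincide. By descent, $\widetilde p$ induces a morphism $p\colon\CU\to V$. By construction $p\circ\sigma=\mathrm{id}_V$. Letting $k$ vary gives infinitely many $d$.
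\end{proof}

\section{Sheaves on rigid varieties}\label{sec:rigid}

We call a smooth connected projective variety $Z$ \emph{very rigid} if
\[
\HH^1(Z,\OO_Z)=\HH^1(Z,T_Z)=0
\]
and $\Aut Z$ acts faithfully on $\Pic(Z)\otimes\BQ$. For a subscheme $C\subset Z$ we write $N_C=\lHom(I_C,\OO_C)$.

\begin{prop}\label{prop:rigid}
Let $Z$ be very rigid, of dimension $N\geq 2$. Let $V$ be a smooth connected projective variety, and $\CC\subset V\times Z$ a flat family of pairwise distinct Cohen--Macaulay subschemes $C_v$ of codimension $2$. Assume that $T_vV\to\HH^0(N_{C_v})$ is surjective for all $v$. Then $V$ is realised in dimension $4N+4$.
\end{prop}

\begin{proof}
We construct an admissible family on $\BP=\BP^{m-1}$, with $m=2N+2$.

The ideal $I=I_{C_v}$ has homological dimension $1$. So $\lExt^i(I,I)=0$ for $i\geq 2$, and $\lExt^1(I,I)=\lExt^1(I,\OO_Z)\otimes I$ maps to zero in $\lExt^1(I,\OO_Z)$. Since $\lHom(I,I)=\lHom(I,\OO_Z)=\OO_Z$, it follows that $\lExt^1(I,I)=N_{C_v}$. These sheaves are the fibres of $\lExt^1(I_\CC,I_\CC)$, so they form a bounded family. Choose a very ample line bundle $L$ such that $L$, $T_Z\otimes L$ and all the $N_{C_v}\otimes L$ have no higher cohomology.

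The automorphisms of $Z$ fixing the class of $L$ form an algebraic group. Its identity component acts trivially on the discrete group $\Pic Z$, so this algebraic group is finite. By faithfulness, there is a line bundle $M_0$ whose class is fixed by none of its nontrivial elements. Set $M=M_0\otimes L^t$ with $t\gg 0$.

Let $\CB_0\subset\HH^0(L)^{\oplus m}$ be the nonempty open set of tuples defining a closed embedding $\iota\colon Z\to\BP$. Let $q$ be the projection of $\CB=\CB_0\times V$ to $V$, with the section given by a point of $\CB_0$. Pushing forward $I_\CC\otimes(\OO_V(t)\boxtimes M)$ along the embeddings gives a flat family with fibres
\[
\CF_{(\iota,v)}=\iota_\ast(I_{C_v}\otimes M).
\]
Conditions (a) and (e) hold for $t\gg 0$.

An isomorphism as in (d) gives an automorphism $\gamma$ of $Z$ such that $\gamma^\ast L\cong L$ and $\gamma^\ast(I_{C_{v'}}\otimes M)\cong I_{C_v}\otimes M$. Taking double duals, $\gamma^\ast M\cong M$, so $\gamma=\mathrm{id}$. Isomorphic ideal sheaves of codimension $2$ on $Z$ are equal, so $v=v'$. This proves (d).

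For $\CF=\CF_{(\iota,v)}$ we have $\lHom(\CF,\CF)=\OO_Z$, and change of rings gives an exact sequence
\begin{equation}\label{eqn:ext}
0\longrightarrow N_{C_v}\longrightarrow\lExt^1_\BP(\CF,\CF)\longrightarrow N_{Z/\BP}\longrightarrow 0.
\end{equation}
The last map is onto because it sends the deformation of $\CF$ along a local vector field to the normal component of that field. As $\HH^1(\OO_Z)=0$, the group $\Ext^1(\CF,\CF)$ injects into the global sections of the middle term. Varying $v$ gives all of $\HH^0(N_{C_v})$. Varying $\iota$ gives a subspace mapping onto $\HH^0(N_{Z/\BP})$, by the Euler and normal sequences and the vanishing of $\HH^1(\OO_Z)$ and $\HH^1(T_Z)$. This proves (b).

Finally, $\Hom(\CF,\CF(1))=\HH^0(L)$. By \eqref{eqn:ext} and the choice of $L$, the dimension of $\Ext^1(\CF,\CF(1))$ is the sum of
\begin{align*}
h^0(N_{C_v}\otimes L)&=h^0(L)-\chi(I_{C_v},I_{C_v}\otimes L),\\
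h^0(N_{Z/\BP}\otimes L)&=m\,h^0(L^2)-h^0(L)-h^0(T_Z\otimes L).
\end{align*}
Both are constant, which proves (c). We conclude by Theorem \ref{thm:transfer}.
\end{proof}

\section{Proof of Theorem \ref{thmA}}\label{sec:main}

Let $V$ be a smooth connected projective variety defined over $\Qbar$. All choices in this section are made over $\Qbar$.

\subsection{A linear system on $\BP^1\times\BP^1$}
Embed $V$ in the projective space of lines of a vector space $F_0$, so that it is cut out by quadrics as a scheme. Let $E_0\subset\Sym^2F_0$ be the annihilator of these quadrics. Identify $F_0$ with a subspace of $F=\HH^0(\OO_{\BP^1}(a))$, for $a\gg 0$, and set $Y=\BP^1\times\BP^1$. Then
\[
E_0\subset F\otimes F=\HH^0(\OO_Y(a,a)).
\]
The union of the spaces $E_0+F\otimes f+f\otimes F$, for $[f]\in V$, is a cone whose dimension grows linearly in $a$. So for large $a$ a general $6$-dimensional subspace $E_1\subset F\otimes F$ meets it only in $0$. Such a subspace also embeds $Y$ in $\BP^5$. Set $E=E_0\oplus E_1$.

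\begin{lemma}\label{lemma:segre}
Let $[f]\in V$ and $f',g'\in F$. If $f'\otimes f+f\otimes g'\in E$, then $g'\equiv f'$ modulo $f$, and $f'$ defines a tangent vector to $V$ at $[f]$.
\end{lemma}

\begin{proof}
By the choice of $E_1$, the tensor lies in $E_0$. Its symmetry gives $g'\equiv f'$. As it lies in $\Sym^2F_0$, we get $f'\in F_0$. As it is annihilated by the equations of $V$, the vector $f'$ is tangent to $V$.
\end{proof}

Embed $Y$ by the linear system $E$, say in $\BP^M$. Let $Y'$ be the intersection of $M-4$ general hypersurfaces of large degree containing $Y$. Away from $Y$, it is a smooth fourfold by Bertini's theorem. It is also smooth along $Y$, since $M-4$ general sections of a globally generated bundle of rank $M-2$ on a surface are everywhere independent. Being a complete intersection, it satisfies
\[
\HH^0(\OO_{Y'}(1))=E,\qquad\HH^1(\OO_{Y'})=0.
\]
By a general projection, we may view $Y\subset Y'$ as smooth subvarieties of $\BP^9$.

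\subsection{Rigidification}
We make the pair $Y\subset Y'$ rigid by von Staudt's constructions, as in the proof of Mn\"ev's theorem used in \cite{Va}. See \cite{Pa,BC} for related rigid configurations.

Let $\Sigma\subset\BP^9$ be a finite set, and $\Lambda$ a finite set of lines, none contained in or tangent to $Y'$. Assume that these lines meet each other and $Y'$ only at points of $\Sigma$. We form the blow-ups
\[
Z\longrightarrow Z_1\longrightarrow Z_0\longrightarrow\BP^9
\]
as follows. The variety $Z_0$ is the blow-up of $\Sigma$. The variety $Z_1$ is the blow-up of the strict transforms of $Y'$ and of the lines, which are disjoint. The variety $Z$ is the blow-up of the preimage $\Gamma\subset Z_1$ of the strict transform $\widetilde Y\subset Z_0$. Note that $\Gamma$ is a $\BP^4$-bundle over $\widetilde Y$.

\begin{lemma}\label{lemma:staudt}
One can choose $\Sigma$ and $\Lambda$ so that $Z$ is very rigid.
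\end{lemma}

\begin{proof}
Choose a general affine chart with coordinates $t_1,\ldots,t_9$ and origin $o$, and let $p_1,\ldots,p_9$ be the points at infinity of the axes. Then the planes $\Pi_i=\langle o,p_1,p_i\rangle$ do not meet $Y'$. Moreover no $p_i$ lies on the tangent variety of $Y'$, which has dimension at most $8$. Choose finitely many \emph{marked points} of $Y'$ in the chart, such that no nonzero section of $N_{Y'/\BP^9}$ vanishes at all of them, and no nonzero section of $N_{Y/Y'}$ vanishes at all those on $Y$.

Let $\Xi\subset\Qbar$ consist of $0$, $1$, all coordinates $\alpha$ of marked points, and the intermediate results in an evaluation at $\alpha$ of its minimal polynomial over $\BZ$, by sums, differences and products starting from $1$ and $\alpha$. Suppose that $\delta\colon\Xi\to\BC$ satisfies
\begin{equation}\label{eqn:derivation}
\delta(\alpha+\beta)=\delta(\alpha)+\delta(\beta),\qquad\delta(\alpha\beta)=\alpha\delta(\beta)+\beta\delta(\alpha),
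\end{equation}
each identity being required whenever its arguments are in $\Xi$. Then $\delta=0$, because minimal polynomials are separable.

Let $\Lambda$ consist of the lines joining the points of the grid $\Xi^9$ to the points $p_i$ and, in each plane $\Pi_i$, of the line at infinity and the lines $t_i=t_1+\beta$ and $t_i=\beta t_1$, for $\beta\in\Xi$. None of them is contained in or tangent to $Y'$. We call these lines and $Y'$ the \emph{centres}, and we let $\Sigma$ be the set of points on at least two centres. It contains the grid, hence the marked points, and the $p_i$.

Consider tangent vectors $\xi_x$ at the points $x\in\Sigma$ and sections $\nu_C$ of the normal bundles of the centres, such that $\xi_x$ maps to $\nu_C(x)$ whenever $x\in C$. We claim that such data are induced by a vector field on $\BP^9$. After subtracting a vector field, we may assume that $\xi$ vanishes on the projective frame $o,p_1,\ldots,p_9,(1,\ldots,1)$. The lines through the $p_i$ show that, on the grid, the $j$th component of $\xi$ is a function $\delta_j$ of $t_j$ alone. We have $\delta_j(0)=\delta_j(1)=0$. The diagonal and the line at infinity of $\Pi_i$ each contain two fixed points, so they and their intersection point are fixed. In particular $\delta_i=\delta_1$. The lines $t_i=t_1+\beta$ and $t_i=\beta t_1$ now give \eqref{eqn:derivation} for $\delta_1$. So $\xi$ vanishes on the grid. Every line of $\Lambda$ then has two fixed points, and the marked points are fixed, so all the $\nu_C$ vanish. At each $x\in\Sigma$, the vector $\xi_x$ is then tangent to two centres whose tangent spaces meet in $0$. This proves the claim.

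For the blow-up $X'$ of a smooth variety $X$ along a smooth centre $C$ of codimension at least $2$, there is the standard exact sequence
\begin{equation}\label{eqn:blowup}
\HH^0(N_{C/X})\longrightarrow\HH^1(T_{X'})\longrightarrow\HH^1(T_X)\longrightarrow\HH^1(N_{C/X}).
\end{equation}
The derived pushforward of $T_{Z_0}$ to $\BP^9$ is $T_{\BP^9}\otimes I_\Sigma$. That of the normal bundle of the strict transform of a centre $C$ is $N_{C/\BP^9}\otimes I_{\Sigma\cap C}$, which has no sections. So $\HH^1(T_{Z_0})$ is the space of tuples $(\xi_x)$ modulo vector fields, and the claim says that the last map in \eqref{eqn:blowup} is injective for $Z_1\to Z_0$. Hence $\HH^1(T_{Z_1})=0$. The normal bundle of $\Gamma$ is an extension of $\OO_\Gamma(-1)$ by the pullback of $N_{\widetilde Y/\widetilde Y'}$. Neither has sections, the latter by the choice of the marked points. So $\HH^1(T_Z)=0$.

Clearly $\HH^1(\OO_Z)=0$ and $\Pic Z$ is torsion-free. An automorphism acting trivially on $\Pic Z$ descends to $\BP^9$. It preserves each exceptional prime divisor, since this is the only effective divisor in its class. So it fixes each point of $\Sigma$, and is the identity.
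\end{proof}

\subsection{The family of subschemes}
Let $D_1\subset Z$ be the exceptional divisor over $\Gamma$, and $D_2$ the strict transform of the exceptional divisor of $Z_1$ over $Y'$. They are smooth and meet transversally along a smooth connected variety $D_{12}$. The morphisms $D_1\to Y$, $D_{12}\to Y$ and $D_2\to Y'$ are composites of projective bundles and blow-ups of smooth centres. Let $A_1$ be the pullback of $\OO_Y(a,0)$ to $D_1$, and $A_2$ that of $\OO_{Y'}(1)$ to $D_2$. Then
\[
\HH^0(A_1)=F,\qquad\HH^0(A_2)=E,\qquad\HH^1(\OO_{D_1})=\HH^1(\OO_{D_2})=0.
\]
The divisor $D_1+D_2$ is the pullback of the exceptional divisor of $Z_1$ over $Y'$, which restricts to $\OO(-1)$ on its fibres $\BP^4$. Hence
\begin{equation}\label{eqn:acyclic}
\HH^\ast(D_i,\OO(D_1+D_2))=\HH^\ast(D_i,A_i^{-1}(D_1+D_2))=0,\qquad i=1,2.
\end{equation}

For $v=[f]\in V$, let $C_1\subset D_1$ be the divisor of $f\in F$, and $C_2\subset D_2$ the divisor of $h=f\otimes f\in E$. On $D_{12}$ we have $h=fg$, where $g$ denotes $f$ viewed as a section of $\OO_Y(0,a)$. So $C_1\cap C_2$ is the divisor of $f$ on $D_{12}$. We define $C_v=C_1\cup C_2$.

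\begin{prop}\label{prop:family}
The subschemes $C_v$ satisfy the hypotheses of Proposition \ref{prop:rigid}.
\end{prop}

\begin{proof}
Write $C=C_v$. The schemes $C_1$, $C_2$ and $C_1\cap C_2$ vary in flat families over $V$. So does $C$, by the exact sequence
\[
0\longrightarrow\OO_C\longrightarrow\OO_{C_1}\oplus\OO_{C_2}\longrightarrow\OO_{C_1\cap C_2}\longrightarrow 0.
\]
Moreover $C$ determines $C_1$, and hence $v$.

Away from $D_{12}$ the scheme $C$ is a local complete intersection. Near a point of $D_{12}$, let $e_i$ be an equation of $D_i$, and extend $f,g,h$ to functions on $Z$ such that $h=fg+e_1w$ for some function $w$. Since $f$ and $h$ do not vanish identically on $D_{12}$, the function $e_2$ is a nonzerodivisor on $C_1$, and $e_1$ is a nonzerodivisor on $C_2$. Therefore
\[
I_C=(e_1,f)\cap(e_2,h)=(e_1e_2,\ e_2f,\ h).
\]
This is the ideal of maximal minors of $\left(\begin{smallmatrix}f&-e_1&0\\ w&g&-e_2\end{smallmatrix}\right)$, so $C$ is Cohen--Macaulay.

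Let $\varphi\in\Hom(I_C,\OO_C)$. The elements $\varphi(e_1e_2)$ define a section of $\OO_C(D_1+D_2)$. It vanishes on $C_1$ and on $C_2$ by \eqref{eqn:acyclic}, so it is zero. Then $e_1\varphi(e_2f)=0$, so $\varphi(e_2f)$ vanishes on $C_2$. Thus $\varphi(e_2f)=e_2\alpha$ for a unique local section $\alpha$ of $\OO_{C_1}$. The relation $e_2h=g\cdot e_2f+w\cdot e_1e_2$ gives
\begin{equation}\label{eqn:match}
\varphi(h)|_{C_1}=g\alpha.
\end{equation}
So $\varphi$ is determined by $\alpha$ and $\varphi(h)|_{C_2}$. These glue to sections of $A_1|_{C_1}$ and $A_2|_{C_2}$, which are first order deformations of the divisors $C_i\subset D_i$. As $\HH^1(\OO_{D_i})=0$, they lift to $f'\in F$ and $h'\in E$. By \eqref{eqn:match}, the section $h'-f'g$ is divisible by $f$ on $D_{12}$. That is, $h'=f'\otimes f+f\otimes g'$ for some $g'\in F$. By Lemma \ref{lemma:segre}, the pair $(f',h')$, and therefore $\varphi$, comes from a tangent vector to $V$.
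\end{proof}

\begin{theorem}\label{thm:realise}
Every smooth connected projective variety defined over $\Qbar$ is realised in dimension $40$, by algebras of embedding dimension $40$.
\end{theorem}

\begin{proof}
By Lemma \ref{lemma:staudt} and Proposition \ref{prop:family}, we can apply Proposition \ref{prop:rigid} with $N=9$. It uses Theorem \ref{thm:transfer} with $m=20$.
\end{proof}

This contains Theorem \ref{thmC}. Theorem \ref{thmA} follows from it by Proposition \ref{prop:consequence}.

\section{Torsion in dimension twelve}\label{sec:torsion}

Points on a surface are Cohen--Macaulay of codimension $2$, and their first order deformations are the tangent vectors. So Proposition \ref{prop:rigid}, applied to the diagonal, shows that every very rigid surface is realised in dimension $12$. We find such surfaces among the Beauville surfaces of Catanese \cite{Ca}.

\begin{lemma}\label{lemma:beauville}
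For every $\ell\geq 2$ there is a very rigid surface $Z$ such that $\HH^2(Z,\BZ)$ has an element of order $\ell$.
\end{lemma}

\begin{proof}
Let $\Delta_1$ and $\Delta_2$ be the hyperbolic triangle groups of types $(\ell,2\ell,3\ell)$ and $(4\ell,5\ell,6\ell)$, acting on the upper half plane $\mathfrak H$. By Garion--Penegini \cite[Thm.~1.2]{GP}, almost all alternating groups have an unmixed Beauville structure with any two given hyperbolic types. This means that, for a large alternating group $\mathfrak A$, there are surjections $\Delta_i\onto\mathfrak A$ with torsion-free kernels $\Delta_i'$, such that $\mathfrak A$ acts freely on the product of the curves $X_i=\mathfrak H/\Delta_i'$. Set
\[
Z=(X_1\times X_2)/\mathfrak A=\mathfrak H^2/\Pi,\qquad\Pi=\Delta_1\times_{\mathfrak A}\Delta_2.
\]
Each $X_i\to X_i/\mathfrak A=\BP^1$ is branched over three points. So $\HH^1(\OO_{X_i})$ and $\HH^1(T_{X_i})$ have no $\mathfrak A$-invariants, and $\HH^1(\OO_Z)=\HH^1(T_Z)=0$ by the K\"unneth formula.

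We check that $\Aut Z$ is trivial. An automorphism lifts to an automorphism of $\mathfrak H^2$ normalising $\Pi$. The group $\Pi$ surjects onto $\Delta_1$ and $\Delta_2$, which are not isomorphic. So the lift preserves the two factors and normalises each $\Delta_i$. Each $\Delta_i$ is its own normaliser, since an automorphism of $\BP^1$ preserving the three distinct branching orders fixes three points. Thus the lift lies in $\Delta_1\times\Delta_2$, and its image in $\mathfrak A\times\mathfrak A$ normalises the diagonal. As $\mathfrak A$ has trivial centre, the lift lies in $\Pi$.

Finally, $\HH_1(Z,\BZ)$ is finite because $\HH^1(\OO_Z)=0$, and it surjects onto $\BZ/\ell$ because $\Delta_1$ does. So the torsion subgroup of $\HH^2(Z,\BZ)$, which is its dual, has an element of order $\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
The surface of Lemma \ref{lemma:beauville} is realised in dimension $12$. By Proposition \ref{prop:consequence}, its second integral cohomology group is a direct summand of each of the groups in the statement.
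\end{proof}

\end{document}
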